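\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\textbf{Remark}}

\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\Sn}{\mathbb{S}^{2n+1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks[4]

\begin{document}
\title[Symmetry and uniqueness for reversed HLS inequalities on $\Hn$]{Symmetry and uniqueness for reversed Hardy-Littlewood-Sobolev inequalities with general exponents on Heisenberg group $\Hn$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify all positive solutions of the Euler-Lagrange system of the reversed Hardy-Littlewood-Sobolev (HLS) inequality on the Heisenberg group $\Hn$ with kernel $|v^{-1}u|^\lambda$. The result holds for every $n\geq1$, every $\lambda\geq2$ and every pair of exponents, conformal or not, with no assumption of symmetry, growth or minimality. Solutions exist exactly on the critical hyperbola. There they are cylindrically symmetric, unique up to translations and dilations, and all of them give extremal functions. In the conformal case this is the Heisenberg analogue of the classification theorems of Li, Xu and Dou-Zhu. Moving planes and rearrangement are replaced by \textit{mass transport along the cosets of a maximal abelian subgroup}.
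\end{abstract}
\maketitle

\section{Introduction}

On $\R^n$, the symmetry of extremal functions of integral inequalities usually comes from rearrangement or from reflection in hyperplanes. The Heisenberg group has no isometric reflection in a hypersurface, and the known classifications of HLS extremals on it rely on conformal invariance. In this paper we prove symmetry and uniqueness for the \textit{reversed Hardy-Littlewood-Sobolev inequality} on $\Hn$ without conformal invariance. The argument covers all admissible Lebesgue exponents and all positive critical points.

\subsection{HLS and reversed HLS inequalities on $\R^n$}
Lieb \cite{Lieb} showed that the sharp constant of the classical HLS inequality is attained, and found the extremal functions in the conformal case. The positive solutions of the conformal Euler-Lagrange equation were classified by Chen, Li and Ou \cite{CLO} and by Li \cite{Li}. For the uniqueness of extremal functions with non-conformal exponents, see the recent preprint \cite{Lu}.

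The reversed inequality, in which the kernel is $|x-y|^\lambda$ with $\lambda>0$ and the exponents lie in $(0,1)$, is due to Dou and Zhu \cite{DZ}; see also \cite{Beckner,NN}. It leads to the equation
\begin{equation}\label{eq Rn}
 U(x)=\int_{\R^n}|x-y|^\lambda U(y)^{-q}dy
\end{equation}
and to the corresponding system. Li \cite{Li} classified the positive solutions of \eqref{eq Rn} for $q\leq1+2n/\lambda$ by moving spheres, and Xu \cite{Xu} excluded larger $q$ by a Pohozaev identity. The conformal system was classified in \cite{DZ}. For the general system, Lei \cite{Lei} studied existence and asymptotics, and Liu \cite{Liu} proved radial symmetry by moving planes.

\subsection{HLS inequality on the Heisenberg group}
We write $\Hn=\mathbb{C}^n\times\R$, with the product
$$(z,t)(z',t')=(z+z',\,t+t'+2\operatorname{Im}(z\cdot\overline{z'})).$$
For $u=(z,t)$ put $|u|=(|z|^4+t^2)^{1/4}$. Then $|v^{-1}u|$ is a left invariant metric \cite{Cygan}. The dilations are $\delta_r(z,t)=(rz,r^2t)$, the homogeneous dimension is $Q=2n+2$, and $du$ is Lebesgue measure. We call a function \textit{cylindrical} if it depends only on $|z|$ and $|t|$.

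The HLS inequality with kernel $|v^{-1}u|^{\alpha-Q}$, $0<\alpha<Q$, goes back to Folland and Stein \cite{FS}. When both exponents equal $p_\alpha=\frac{2Q}{Q+\alpha}$, Frank and Lieb \cite{FL} proved that its sharp constant is
\begin{equation}\label{D}
 D_{n,\alpha}=\Bigl(\frac{\pi^{n+1}}{2^{n-1}n!}\Bigr)^{(Q-\alpha)/Q}\frac{n!\,\Gamma(\alpha/2)}{\Gamma^2((Q+\alpha)/4)},
\end{equation}
and that up to symmetries the only extremal function is
\begin{equation}\label{H}
 H(z,t)=\bigl((1+|z|^2)^2+t^2\bigr)^{-(Q+\alpha)/4}.
\end{equation}
For $\alpha=2$, Jerison and Lee \cite{JL} had classified the positive critical points of finite energy. The energy assumption was later weakened and then removed, see \cite{CLMR,FV,JLi}. Symmetry results based on adapted reflections can be found in \cite{BP}, for solutions assumed to be radial in $z$, and in \cite{PV}, for the scalar integral equation with a positive power. For non-conformal exponents extremal functions exist \cite{XHan,CLT}, but we know of no classification of them.

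\subsection{Reversed HLS inequalities on the Heisenberg group}
Let
\begin{equation}\label{admissible}
 \lambda>0,\qquad 0<p_1,p_2<1,\qquad \frac1{p_1}+\frac1{p_2}=2+\frac\lambda Q .
\end{equation}
We denote by $\Lambda=\Lambda(n,\lambda,p_1)$ the largest constant such that
\begin{equation}\label{rHLS}
 \int_{\Hn}\int_{\Hn}F(u)|v^{-1}u|^\lambda G(v)\,du\,dv\geq\Lambda\|F\|_{p_1}\|G\|_{p_2}
\end{equation}
for all nonnegative $F\in L^{p_1}(\Hn)$ and $G\in L^{p_2}(\Hn)$. An \textit{extremal pair} is a pair of nonzero functions giving equality.

Han and Zhang \cite{HZ} proved that $\Lambda>0$; see also \cite{KRS} for homogeneous groups. In the conformal case $\lambda=\alpha-Q$, $p_1=p_2=p_\alpha$, they obtained an extremal pair by a subcritical approximation. They did not identify it, and they pointed to the ineffectiveness of moving planes and moving spheres on $\Hn$ as the main difficulty.

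The Euler-Lagrange system of \eqref{rHLS} is
\begin{equation}\label{system}
 \begin{cases}
 U(u)=\displaystyle\int_{\Hn}|v^{-1}u|^\lambda V(v)^{-q_2}dv,\\[3mm]
 V(u)=\displaystyle\int_{\Hn}|v^{-1}u|^\lambda U(v)^{-q_1}dv.
 \end{cases}
\end{equation}
By a \textit{positive solution} we mean any pair of measurable functions $U,V:\Hn\to(0,\infty)$ satisfying \eqref{system} at every point. We first extend the existence theorem of \cite{HZ} to all exponents.

\begin{proposition}[Attainability]\label{prop exist}
Assume \eqref{admissible} and put $q_i=1/(1-p_i)$. Then $\Lambda$ is positive and attained. Every extremal pair equals $(c_1U^{-q_1},c_2V^{-q_2})$ a.e., where $c_1,c_2>0$ and $(U,V)$ is a positive solution of \eqref{system}.
\end{proposition}

Our main result describes all positive solutions.

\begin{theorem}[Classification]\label{thm main}
Let $n\geq1$, $\lambda\geq2$ and $q_1,q_2>0$.

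\textup{(1)} System \eqref{system} has a positive solution if and only if
\begin{equation}\label{hyperbola}
 q_1,q_2>1\quad\text{and}\quad\frac1{q_1-1}+\frac1{q_2-1}=\frac\lambda Q .
\end{equation}

\textup{(2)} If \eqref{hyperbola} holds, there is a positive solution $(U_0,V_0)$ whose components are $C^1$, cylindrical, and nondecreasing in $|z|$ and $|t|$. The positive solutions are exactly the pairs
\begin{equation}\label{family}
 U(u)=r^{-\frac Q{q_1-1}}U_0(\delta_r(u_0^{-1}u)),\qquad
 V(u)=r^{-\frac Q{q_2-1}}V_0(\delta_r(u_0^{-1}u)),
\end{equation}
with $r>0$ and $u_0\in\Hn$.

\textup{(3)} If \eqref{hyperbola} holds and $p_i=1-1/q_i$, the extremal pairs of \eqref{rHLS} are exactly $(c_1U^{-q_1},c_2V^{-q_2})$, with $c_1,c_2>0$ and $(U,V)$ as in \eqref{family}.
\end{theorem}

Under the substitution $p_i=1-1/q_i$, conditions \eqref{hyperbola} and \eqref{admissible} coincide. So part (3) gives symmetry and uniqueness of the extremal pair for every admissible $(p_1,p_2)$. In the conformal case one solution can be written down, and uniqueness identifies all the others.

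\begin{corollary}[Conformal case]\label{cor conformal}
Let $\alpha\geq Q+2$ and $\lambda=\alpha-Q$.

\textup{(1)} For $q>0$, the equation $U(u)=\int_{\Hn}|v^{-1}u|^{\lambda}U(v)^{-q}dv$ has a positive solution if and only if $q=\frac{\alpha+Q}{\alpha-Q}$. For this $q$, its positive solutions are
$$U(u)=r^{-\lambda/2}U_0(\delta_r(u_0^{-1}u)),\qquad U_0(z,t)=b\bigl((1+|z|^2)^2+t^2\bigr)^{\lambda/4},$$
where $r>0$, $u_0\in\Hn$, and $b>0$ depends only on $n$ and $\alpha$.

\textup{(2)} For $p_1=p_2=p_\alpha$, the constant $\Lambda$ is given by formula \eqref{D}. The extremal pairs are $(H,H)$, with $H$ as in \eqref{H}, up to constant factors and a common translation and dilation.

\textup{(3)} For $0<p\leq p_\alpha$ and nonnegative, nonzero $f,g\in L^p(\Sn)$,
\begin{equation}\label{sphere}
 \int_{\Sn}\int_{\Sn}f(\xi)|1-\xi\cdot\bar\eta|^{\frac\lambda2}g(\eta)\,d\xi d\eta\geq
 |\Sn|^{2-\frac2p}\frac{n!\,\Gamma(\alpha/2)}{\Gamma^2((Q+\alpha)/4)}\|f\|_p\|g\|_p .
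\end{equation}
Constant functions give equality, and for $p<p_\alpha$ no other functions do.
\end{corollary}

\begin{remark}
The range $0<\lambda<2$ is covered by Proposition \ref{prop exist} but not by Theorem \ref{thm main}. In that range the kernel is not convex in $t$, and we do not prove symmetry or uniqueness there.
\end{remark}

We now describe the proof of Theorem \ref{thm main}. Write $z=x+iy$. The sets $\{x=\text{const}\}$ are the cosets of an abelian subgroup of dimension $n+1=Q/2$. On the product of two cosets the function $|v^{-1}u|^2$ is jointly convex. The isometry $\sigma(z,t)=(\bar z,-t)$ preserves every coset, so a solution can be transported to its mirror image by a map which stays inside the cosets. Testing \eqref{system} with the displacement gives a lower bound for the mean distortion of $|v^{-1}u|^2$, and H\"older's inequality gives an upper bound. The two bounds match because the dimension of the cosets is exactly $Q/2$. This forces the transport to be a left translation, and the conjugates of $\sigma$ then generate cylindrical symmetry. Finally, on cylindrical functions the kernel is log-convex in the variables $(\log|z|^2,\log|t|)$, and a second transport in these variables gives uniqueness.

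Several tools are borrowed. The triangular map is due to Knothe \cite{Knothe}. Convexity along transport as a source of uniqueness is McCann's idea \cite{McCann}, and transport proofs of sharp inequalities appear in \cite{Barthe,CNV}. It was applied to critical points of two-component functionals on the line in \cite{CCELM}, and to minimizers of a different reversed HLS inequality on $\R^n$ in \cite{CDDFH}. Logarithmic coordinates are a standard device for unconditional convex bodies, see \cite{CFM}. The growth estimates and the Pohozaev identity in Section \ref{sec system} follow their Euclidean versions in \cite{Li,Xu,Lei}.

Section \ref{sec exist} contains the proof of Proposition \ref{prop exist}, and Section \ref{sec system} collects basic facts on \eqref{system} and on triangular maps. Symmetry is proved in Section \ref{sec sym} and uniqueness in Section \ref{sec unique}. Section \ref{sec sharp} completes the proofs of Theorem \ref{thm main} and Corollary \ref{cor conformal}.

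Throughout, $m=\lambda/2$, $N=n+1=Q/2$ and $\la u\ra=1+|u|$. The letter $C$ stands for positive constants that may change at each occurrence, and $a\asymp b$ means $C^{-1}b\leq a\leq Cb$.

\section{Extremal functions on $\Hn$}\label{sec exist}

In this section $\lambda>0$ is arbitrary. Put
$$K(u,v)=|v^{-1}u|^\lambda,\qquad IG(u)=\int_{\Hn}K(u,v)G(v)dv,$$
and let $\mathcal G$ be the set of measurable $G\geq0$ with $0<\int\la v\ra^\lambda G\,dv<\infty$.

\begin{lemma}\label{lem potential}
\textup{(1)} If $G\geq0$ is not a.e. zero and $IG$ is finite at two distinct points, then $G\in\mathcal G$.

\textup{(2)} If $G\in\mathcal G$, then $IG$ is continuous and $IG\asymp\la u\ra^\lambda$.

\textup{(3)} Consider all $G\in\mathcal G$ with $\int G=1$ and $IG(0)=\min IG=1$. The functions $IG$ are locally equicontinuous, and $IG\asymp\la u\ra^\lambda$ with constants depending only on $\lambda$.
\end{lemma}

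\begin{proof}
If $u_1\neq u_2$, then $K(u_1,v)+K(u_2,v)\asymp\la v\ra^\lambda$, which gives (1).

Since $K(u,v)\leq\la u\ra^\lambda\la v\ra^\lambda$, dominated convergence shows that $IG$ is continuous and that $|u|^{-\lambda}IG(u)\to\int G$ as $|u|\to\infty$. Also $IG>0$ everywhere. This gives (2).

For (3), let $\beta=\min\{1,1/\lambda\}$ and $h=(IG)^\beta$. We combine the triangle inequality with Minkowski's inequality if $\lambda\geq1$, and with the subadditivity of $s^\lambda$ if $\lambda<1$. In both cases
$$|h(u)-h(u')|\leq|u^{-1}u'|^{\lambda\beta}\leq h(u)+h(u').$$
In particular $\max\{1,|u|^{\lambda\beta}-1\}\leq h(u)\leq1+|u|^{\lambda\beta}$, and (3) follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop exist}]
Write $\mathcal J(F,G)=\int F\,IG\,du/(\|F\|_{p_1}\|G\|_{p_2})$. By \eqref{admissible}, $\mathcal J$ is invariant under a common left translation or dilation, and under multiplication of $F$ or $G$ by a constant. If $\mathcal J(F,G)<\infty$, then $F,G\in\mathcal G$ by Lemma \ref{lem potential}(1).

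The conjugate exponent of $p_i$ is $p_i'=1-q_i<0$, and \eqref{admissible} gives $\lambda(q_i-1)>Q$. So for $W\asymp\la u\ra^\lambda$ the integral $\int W^{p_i'}$ is finite, and the reversed H\"older inequality reads
\begin{equation}\label{rHolder}
 \int FW\,du\geq\|F\|_{p_i}\|W\|_{p_i'},
\end{equation}
with equality if and only if $F=cW^{-q_i}$ a.e.

\textbf{Step 1.} Let $(F_j,G_j)$ be a minimizing sequence. By the invariances we may assume that $G_j$ is normalized as in Lemma \ref{lem potential}(3). By \eqref{rHolder} we may then replace $F_j$ by $(IG_j)^{-q_1}$. Thus $F_j\asymp\la u\ra^{-\lambda q_1}$ uniformly in $j$, and by the Arzel\`a-Ascoli theorem a subsequence converges pointwise to some $F$.

Since $\la u\ra^{-\lambda q_1}\in\mathcal G$, we have $IF_j\asymp\la u\ra^\lambda$ uniformly in $j$, and $IF_j\to IF$ pointwise. By \eqref{rHolder} and dominated convergence,
$$\mathcal J(F_j,G_j)\geq\frac{\|IF_j\|_{p_2'}}{\|F_j\|_{p_1}}\longrightarrow\frac{\|IF\|_{p_2'}}{\|F\|_{p_1}}=\mathcal J\bigl(F,(IF)^{-q_2}\bigr)>0 .$$
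Hence $\Lambda$ is positive and attained.

\textbf{Step 2.} If $(F,G)$ is extremal, the equality case of \eqref{rHolder} gives $F=a_1(IG)^{-q_1}$ and $G=a_2(IF)^{-q_2}$ a.e., with $a_1,a_2>0$. As $q_1q_2\neq1$, there are $b_1,b_2>0$ with $a_2b_1b_2^{q_2}=a_1b_2b_1^{q_1}=1$. Then $U=b_1IG$ and $V=b_2IF$ solve \eqref{system}.
\end{proof}

\section{Euler-Lagrange system and triangular maps}\label{sec system}

From now on $\lambda\geq2$, that is, $m\geq1$. For $u=(z,t)$ and $v=(z',t')$ put
\begin{equation}\label{A}
\begin{aligned}
 A(u,v)&=|z-z'|^2+i\bigl(t-t'+2\operatorname{Im}(z\cdot\overline{z'})\bigr)\\
 &=|z|^2+|z'|^2-2\bar z\cdot z'+i(t-t').
\end{aligned}
\end{equation}
Then $|A|=|v^{-1}u|^2$ and $K=|A|^m$. All gradients below are Euclidean. We have $|A|\leq\la u\ra^2\la v\ra^2$, $|\nabla_zA|\leq C\la u\ra\la v\ra$ and $|\partial_tA|=1$. Since $m\geq1$, the kernel $K$ is locally Lipschitz, and for $u\neq v$
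\begin{equation}\label{gradK}
 \la u\ra|\nabla_zK(u,v)|+\la u\ra^2|\partial_tK(u,v)|\leq C\la u\ra^\lambda\la v\ra^\lambda .
\end{equation}

\begin{lemma}\label{lem basic}
Let $q_1,q_2>0$ and let $(U,V)$ be a positive solution of \eqref{system}. Then \eqref{hyperbola} holds, $U\in C^1(\R^{2n+1})$, and
\begin{equation}\label{gradU}
 U\asymp\la u\ra^\lambda,\qquad\la u\ra|\nabla_zU|+\la u\ra^2|\partial_tU|\leq CU .
\end{equation}
The same is true of $V$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem potential}, $U^{-q_1},V^{-q_2}\in\mathcal G$ and $U,V\asymp\la u\ra^\lambda$. Hence $\la u\ra^{\lambda(1-q_i)}$ is integrable, so $q_i>1$. By \eqref{gradK} we may differentiate under the integral sign. This gives $U,V\in C^1$ and \eqref{gradU}.

By \eqref{system} and Tonelli's theorem,
\begin{equation}\label{M}
 M:=\int U^{1-q_1}du=\int V^{1-q_2}dv=\iint U(u)^{-q_1}K(u,v)V(v)^{-q_2}du\,dv .
\end{equation}
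Let $\mathcal D$ be the generator of the dilations. Differentiating $\int U(\delta_ru)^{1-q_1}du=r^{-Q}M$ at $r=1$ gives $\int U^{-q_1}\mathcal DU=QM/(q_1-1)$, and similarly for $V$. On the other hand $(\mathcal D_u+\mathcal D_v)K=\lambda K$, so
$$\int U^{-q_1}\mathcal DU\,du+\int V^{-q_2}\mathcal DV\,dv=\lambda M .$$
All these integrals converge absolutely by \eqref{gradK} and \eqref{gradU}. This proves \eqref{hyperbola}.
\end{proof}

For a positive solution we will use the notation
\begin{equation}\label{notation}
 \kappa_i=\frac1{q_i-1},\qquad\theta_i=\frac{N\kappa_i}m,\qquad\mu_1=U^{1-q_1},\qquad\mu_2=V^{1-q_2}.
\end{equation}
Then $U^{-q_1}=\mu_1^{1+\kappa_1}$ and $V^{-q_2}=\mu_2^{1+\kappa_2}$. Since $N/m=Q/\lambda$, Lemma \ref{lem basic} gives
\begin{equation}\label{decay}
 \theta_1+\theta_2=1,\qquad\mu_i\asymp\la u\ra^{-\lambda/\kappa_i},\qquad\lambda/\kappa_i>Q .
\end{equation}
By \eqref{system} and \eqref{M},
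\begin{equation}\label{P}
 d\mathbb P=M^{-1}\mu_1(u)^{1+\kappa_1}K(u,v)\mu_2(v)^{1+\kappa_2}du\,dv
\end{equation}
is a probability measure on $\Hn\times\Hn$ whose marginals have densities $\mu_1/M$ and $\mu_2/M$.

Next we recall Knothe's map \cite{Knothe} in the form we need.

\begin{lemma}\label{lem Knothe}
Let $\rho,\tilde\rho$ be positive continuous functions on $\R^k$ with the same integral. Suppose both are at most $\prod_jh(w_j)$, where $h$ is bounded and integrable on $\R$. Then there is a continuous bijection $T$ of $\R^k$ such that $T_j$ depends only on $w_1,\dots,w_j$, the derivative $\partial_jT_j$ is continuous and positive, and $J=\prod_j\partial_jT_j$ satisfies
\begin{equation}\label{change}
 (\tilde\rho\circ T)\,J=\rho,\qquad\int\varphi\,dw=\int(\varphi\circ T)\,J\,dw\quad\text{for all Borel }\varphi\geq0 .
\end{equation}
If $\rho,\tilde\rho$ are jointly continuous in $w$ and a parameter, with a fixed $h$, then so are $T$ and $\partial_jT_j$.
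\end{lemma}

\begin{proof}
Let $\rho_j(w_1,\dots,w_j)$ be the integral of $\rho$ in the last $k-j$ variables, and define $\tilde\rho_j$ in the same way. These functions are positive, and continuous by dominated convergence. Define $T_j$ recursively by
$$\frac{\int_{-\infty}^{T_j}\tilde\rho_j(T_1,\dots,T_{j-1},s)ds}{\tilde\rho_{j-1}(T_1,\dots,T_{j-1})}
=\frac{\int_{-\infty}^{w_j}\rho_j(w_1,\dots,w_{j-1},s)ds}{\rho_{j-1}(w_1,\dots,w_{j-1})}.$$
Then $T_j$ is continuous, also in the parameter, and is an increasing $C^1$ bijection of $\R$ as a function of $w_j$. Differentiating in $w_j$ and multiplying over $j$ gives the first identity in \eqref{change}. The second follows by substituting one variable at a time.
\end{proof}

\begin{lemma}\label{lem parts}
Let $\mu,\phi\in C^1(\R)$ with $\mu>0$ and $\phi'\geq-1$. If $\mu$, $\phi\mu'$ and $\phi\mu/(1+|s|)$ are integrable, then $\mu\phi'$ is integrable and $\int\mu\phi'=-\int\phi\mu'$.
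\end{lemma}

\begin{proof}
The last assumption gives sequences $a_k\downarrow-\infty$ and $b_k\uparrow+\infty$ along which $\phi\mu\to0$. Integrate by parts on $[a_k,b_k]$ and apply monotone convergence to $\mu(1+\phi')$.
\end{proof}

\section{Cylindrical symmetry on $\Hn$}\label{sec sym}

Let $\sigma(z,t)=(\bar z,-t)$, and let $L_a$ denote left translation by $a\in\Hn$. Both preserve $K$ and Lebesgue measure.

\begin{proposition}\label{prop reflection}
For every positive solution $(U,V)$ of \eqref{system} there is $a\in\Hn$ such that $U\circ\sigma\circ L_a=U$ and $V\circ\sigma\circ L_a=V$.
\end{proposition}

\begin{proof}
Write $z=x+iy$ and $u=(x,w)$ with $w=(y,t)\in\R^N$, and similarly $v=(x',w')$. Then $\sigma(x,w)=(x,-w)$. In this proof $\E$ denotes integration with respect to \eqref{P}. Quantities with index $1$ are evaluated at $u$, and those with index $2$ at $v$.

\textbf{Step 1.} \textit{The transport maps.} For $i=1,2$ define
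$$\varepsilon_i=\min\Bigl\{\frac1N,\frac{\kappa_i}{1+\kappa_i}\Bigr\},\qquad\gamma_i=\frac1{1-\varepsilon_i},\qquad k_i=(1+\kappa_i)(1-\varepsilon_i)-1 .$$
A direct computation gives
\begin{equation}\label{exponents}
 \gamma_i-1=\min\Bigl\{\frac1{N-1},\kappa_i\Bigr\},\qquad Nk_i=\max\{(N-1)\kappa_i-1,\,0\}.
\end{equation}

Put $\tilde\mu_i=\mu_i\circ\sigma$. For each fixed $x$, the functions $\mu_i(x,\cdot)^{\gamma_i}$ and $\tilde\mu_i(x,\cdot)^{\gamma_i}$ have the same integral over $\R^N$. By \eqref{decay} both are bounded by
$$C\la u\ra^{-Q}\leq C\prod_{j=1}^N(1+|w_j|)^{-Q/(n+2)},$$
and $Q/(n+2)>1$. We apply Lemma \ref{lem Knothe} with $x$ as a parameter. This gives continuous maps
$$T^i(x,w)=(x,w+X^i(x,w)),\qquad X^i=(X^i_y,X^i_t)\in\R^n\times\R,$$
with Jacobians $J_i=\prod_{j=1}^N(1+\partial_{w_j}X^i_j)$, such that $\tilde\mu_i\circ T^i=\mu_iJ_i^{\varepsilon_i-1}$. Consequently
$$(\tilde\mu_i\circ T^i)J_i=\mu_iJ_i^{\varepsilon_i},\qquad(\tilde\mu_i\circ T^i)^{1+\kappa_i}J_i=\mu_i^{1+\kappa_i}J_i^{-k_i}.$$
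The three integrals in \eqref{M} do not change when $\mu_1,\mu_2$ are replaced by $\tilde\mu_1,\tilde\mu_2$. Changing variables in them by \eqref{change}, we obtain
\begin{equation}\label{identities}
 \E J_1^{\varepsilon_1}=\E J_2^{\varepsilon_2}=1,\qquad\E\bigl[R^mJ_1^{-k_1}J_2^{-k_2}\bigr]=1,
\end{equation}
where
$$R(u,v)=\frac{|A(T^1u,T^2v)|}{|A(u,v)|}.$$

\textbf{Step 2.} \textit{Testing the system with the displacement.} We claim that $e_i:=\E J_i^{1/N}$ is finite and that
\begin{equation}\label{test}
\begin{aligned}
 \E\bigl[X^1\cdot\nabla_w\log K\bigr]&\geq N\kappa_1(e_1-1),\\
 \E\bigl[X^2\cdot\nabla_{w'}\log K\bigr]&\geq N\kappa_2(e_2-1),
\end{aligned}
\end{equation}
where the integrals converge absolutely. We treat the first inequality and drop the index.

Let $\beta=(\gamma-1)\lambda/\kappa$. By \eqref{exponents} and \eqref{decay}, we have $\beta\geq\min\{Q/(N-1),\lambda\}\geq2$ and $\mu^{\gamma-1}\asymp\la u\ra^{-\beta}$. Since $T$ pushes $\mu^\gamma$ forward to $\tilde\mu^\gamma$,
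$$\int\mu\,\frac{\la Tu\ra^\beta}{\la u\ra^\beta}du\leq C\int\mu^\gamma\la Tu\ra^\beta du=C\int\tilde\mu^\gamma\la u\ra^\beta du\leq C\int\tilde\mu\,du<\infty .$$
Moreover $|X_y|\leq\la u\ra+\la Tu\ra$ and $|X_t|\leq\la u\ra^2+\la Tu\ra^2$. Therefore
\begin{equation}\label{integrable}
 \int\mu\Bigl(\frac{|X_y|}{\la u\ra}+\frac{|X_t|}{\la u\ra^2}\Bigr)du<\infty .
\end{equation}
By \eqref{gradK}, \eqref{gradU} and \eqref{integrable}, the function $X\cdot\nabla_w\log K$ is $\mathbb P$-integrable. Fubini's theorem and \eqref{system} give
$$\E\bigl[X\cdot\nabla_w\log K\bigr]=\frac1M\int U^{-q}X\cdot\nabla_wU\,du=-\frac\kappa M\int X\cdot\nabla_w\mu\,du .$$

On a line parallel to the $y_j$-axis we have $\la u\ra\leq C(1+|y_j|)$, and on a line parallel to the $t$-axis we have $\la u\ra^2\leq C(1+|t|)$, with $C$ depending on the line. So by \eqref{gradU} and \eqref{integrable}, Lemma \ref{lem parts} applies to $\mu$ and $X_j$ on almost every line parallel to the $w_j$-axis. We integrate in the remaining variables, using Tonelli's theorem for $\mu(1+\partial_{w_j}X_j)\geq0$. It follows that $\partial_{w_j}X_j\in L^1(\mu\,du)$ and
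$$\E\bigl[X\cdot\nabla_w\log K\bigr]=\kappa\,\E[\dv_wX].$$
The arithmetic-geometric mean inequality gives $\dv_wX\geq N(J^{1/N}-1)$, which proves the claim.

\textbf{Step 3.} \textit{A lower bound for $\E R$.} Fix $x\neq x'$ and let $c=|x-x'|^2>0$. By \eqref{A}, $|A|=\Theta(Y,\tau)$, where
$$\Theta(Y,\tau)=\sqrt{(c+|Y|^2)^2+\tau^2},\qquad Y=y-y',\qquad\tau=t-t'+2(x'\cdot y-x\cdot y').$$
The pair $(Y,\tau)$ depends linearly on $(w,w')$. With $P=c+|Y|^2>0$, the second derivative of $\Theta$ in the direction $(\dot Y,\dot\tau)$ equals
$$\frac{2P|\dot Y|^2}\Theta+\frac{(P\dot\tau-2\tau\,Y\cdot\dot Y)^2}{\Theta^3},$$
which is positive unless $(\dot Y,\dot\tau)=0$. Thus $\Theta$ is strictly convex. Since $T^1$ and $T^2$ do not change $x$ and $x'$, the tangent plane inequality for $|A|$ reads
\begin{equation}\label{tangent}
 R\geq1+\frac1m\bigl(X^1\cdot\nabla_w\log K+X^2\cdot\nabla_{w'}\log K\bigr).
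\end{equation}
Equality holds only if $(Y,\tau)$ takes the same value at $(T^1u,T^2v)$ as at $(u,v)$. Integrating, and using \eqref{test} and $\theta_1+\theta_2=1$, we get
\begin{equation}\label{lower}
 \E R\geq\theta_1e_1+\theta_2e_2 .
\end{equation}

\textbf{Step 4.} \textit{An upper bound for $\E R$.} Put $a_i=Nk_i/m$. By \eqref{exponents}, $0\leq a_i\leq\theta_i$. We also have
\begin{equation}\label{sum}
 \frac1m+a_1+a_2\leq1 .
\end{equation}
Indeed, if $k_1=k_2=0$ this is the assumption $m\geq1$. Otherwise \eqref{exponents} gives
$$1+Nk_1+Nk_2\leq(N-1)(\kappa_1+\kappa_2)\leq m .$$
Now write
$$R=\bigl(R^mJ_1^{-k_1}J_2^{-k_2}\bigr)^{1/m}\bigl(J_1^{1/N}\bigr)^{a_1}\bigl(J_2^{1/N}\bigr)^{a_2}.$$
H\"older's inequality for the probability measure $\mathbb P$, together with \eqref{identities} and \eqref{sum}, yields $\E R\leq e_1^{a_1}e_2^{a_2}$. Since $0<N\varepsilon_i\leq1$, Jensen's inequality gives $1=\E J_i^{\varepsilon_i}\leq e_i^{N\varepsilon_i}$, so $e_i\geq1$. Hence
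\begin{equation}\label{upper}
 \E R\leq e_1^{\theta_1}e_2^{\theta_2}\leq\theta_1e_1+\theta_2e_2 .
\end{equation}

\textbf{Step 5.} \textit{The equality case.} By \eqref{lower} and \eqref{upper}, equality holds in \eqref{tangent} for almost every $(u,v)$. By Step 3 and continuity,
$$X^1_y(u)=X^2_y(v),\qquad X^1_t(u)-X^2_t(v)+2\bigl(x'\cdot X^1_y(u)-x\cdot X^2_y(v)\bigr)=0$$
for all $u,v$. The first identity shows that $X^1_y$ and $X^2_y$ equal one constant vector $y_0$. The second then becomes
$$X^1_t(u)-2y_0\cdot x=X^2_t(v)-2y_0\cdot x',$$
so both sides equal a constant $t_0$. Therefore
$$T^1(z,t)=T^2(z,t)=(z+iy_0,\ t+t_0+2y_0\cdot x)=L_a(z,t),\qquad a=(iy_0,t_0).$$
In particular $J_1=J_2=1$, and Step 1 gives $\mu_i\circ\sigma\circ L_a=\mu_i$ for $i=1,2$.
\end{proof}

\begin{proposition}\label{prop cylindrical}
For every positive solution $(U,V)$ of \eqref{system} there is $u_0\in\Hn$ such that $U\circ L_{u_0}$ and $V\circ L_{u_0}$ are cylindrical.
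\end{proposition}

\begin{proof}
A unitary matrix $B\in\mathrm U(n)$ acts on $\Hn$ by $B(z,t)=(Bz,t)$. Let $\mathcal O$ be the group generated by $\mathrm U(n)$ and $\sigma$. It consists of linear automorphisms of $\Hn$ preserving the norm, and the $\mathcal O$-invariant functions are exactly the cylindrical ones. Let $\mathcal S$ be the group of all maps $L_a\circ O$, with $a\in\Hn$ and $O\in\mathcal O$, that preserve both $U$ and $V$.

We first show that the homomorphism $L_a\circ O\mapsto O$ maps $\mathcal S$ onto $\mathcal O$. Apply Proposition \ref{prop reflection} to the solution $(U\circ B,V\circ B)$. This shows that the image contains $B\sigma B^{-1}$ for every $B\in\mathrm U(n)$. The group generated by these elements is invariant under conjugation by $\mathrm U(n)$. It contains $\sigma$, and it contains $B\sigma B^{-1}\sigma=B^2$ for every diagonal $B$. Hence it contains all diagonal unitary matrices, and by the spectral theorem it equals $\mathcal O$.

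Each element of $\mathcal S$ is a volume preserving affine map of $\R^{2n+1}$. It preserves the set $\{U\leq2\min U\}$, which is compact and has positive measure, so it fixes the Euclidean centroid $u_0$ of this set. If $L_a\circ O\in\mathcal S$, then $L_{u_0}^{-1}\circ L_a\circ O\circ L_{u_0}$ has the form $L_{a'}\circ O$ and fixes the origin. Thus it equals $O$, and so $O$ preserves $U\circ L_{u_0}$ and $V\circ L_{u_0}$.
\end{proof}

\section{Uniqueness of cylindrical solutions on $\Hn$}\label{sec unique}

For $s=(s_1,s_2)\in\R^2$ let
$$\Omega_s=\{(z,t):|z|^2=e^{s_1},\ |t|=e^{s_2}\},\qquad\ell(s)=ns_1+s_2 .$$
We write $\varphi(s)$ for the value of a cylindrical function $\varphi$ on $\Omega_s$. With $c_n=|\mathbb S^{2n-1}|$,
$$\int_{\Hn}\varphi\,du=c_n\int_{\R^2}\varphi(s)e^{\ell(s)}ds .$$
Let $\bar K(s,s')$ be the average of $K$ over $\Omega_s\times\Omega_{s'}$.

\begin{lemma}\label{lem logconvex}
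The function $\log\bar K$ is $C^1$ on $\R^4$, and its four partial derivatives lie in $(0,m]$. For all $s,s',h,h'\in\R^2$,
\begin{equation}\label{logconvex}
 \log\bar K(s+h,s'+h')\geq\log\bar K(s,s')+(h,h')\cdot\nabla\log\bar K(s,s'),
\end{equation}
and equality implies $h_1=h_2=h_1'=h_2'$.
\end{lemma}

\begin{proof}
Let $\zeta,\zeta'$ be uniformly distributed on $\mathbb S^{2n-1}$ and $\iota,\iota'$ on $\{-1,1\}$, all four independent, and put $\omega=\bar\zeta\cdot\zeta'$. Define
$$\mathcal N(a,c,t,t')=\Bigl(\operatorname{Avg}\bigl|a-c\,\omega+i(\iota t-\iota't')\bigr|^m\Bigr)^{1/m},\qquad(a,c,t,t')\in\R^4 .$$
By \eqref{A}, $\bar K(s,s')=\mathcal N(P(s,s'))^m$, where
$$P(s,s')=\bigl(e^{s_1}+e^{s_1'},\ 2e^{(s_1+s_1')/2},\ e^{s_2},\ e^{s_2'}\bigr).$$
Since $m\geq1$, $\mathcal N$ is a seminorm. It is even in each of $c,t,t'$ by the symmetry of $\omega,\iota,\iota'$, and therefore also in $a$.

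The law of $\omega$ is rotation invariant and has no atom at $0$. So for $c>0$, both the real and the imaginary part of $a-c\,\omega+i(\iota t-\iota't')$ are nonzero almost surely. This has two consequences. First, $\mathcal N$ is positive and $C^1$ on $(0,\infty)^4$, by dominated convergence. Second, $\mathcal N^m$ is strictly convex in each of $a,t,t'$ separately, because $r\mapsto(r^2+b^2)^{m/2}$ is strictly convex for $b\neq0$. Together with evenness this gives
$$\partial_a\mathcal N>0,\quad\partial_c\mathcal N\geq0,\quad\partial_t\mathcal N>0,\quad\partial_{t'}\mathcal N>0\qquad\text{on }(0,\infty)^4 .$$

Let $P=P(s,s')$ and $\tilde P=P(s+h,s'+h')$. Convexity and homogeneity give $\mathcal N(\tilde P)\geq\nabla\mathcal N(P)\cdot\tilde P$. In other words,
\begin{equation}\label{five}
 \frac{\mathcal N(\tilde P)}{\mathcal N(P)}\geq b_1e^{h_1}+b_2e^{h_1'}+b_3e^{(h_1+h_1')/2}+b_4e^{h_2}+b_5e^{h_2'},
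\end{equation}
where, with the derivatives evaluated at $P$,
$$(b_1,\dots,b_5)=\frac1{\mathcal N(P)}\bigl(e^{s_1}\partial_a\mathcal N,\ e^{s_1'}\partial_a\mathcal N,\ 2e^{(s_1+s_1')/2}\partial_c\mathcal N,\ e^{s_2}\partial_t\mathcal N,\ e^{s_2'}\partial_{t'}\mathcal N\bigr).$$
Here $b_3\geq0$, the other $b_j$ are positive, and $\sum b_j=1$ by Euler's identity. By the chain rule,
$$\frac1m(h,h')\cdot\nabla\log\bar K=b_1h_1+b_2h_1'+b_3\frac{h_1+h_1'}2+b_4h_2+b_5h_2' .$$
This gives the bounds on the derivatives. Jensen's inequality applied to the right side of \eqref{five} gives \eqref{logconvex}, and the strict convexity of the exponential gives the equality case.
\end{proof}

\begin{proposition}\label{prop unique}
Let $(U,V)$ and $(\tilde U,\tilde V)$ be cylindrical positive solutions of \eqref{system}. Then there is $r>0$ such that $U=r^{-Q\kappa_1}\tilde U\circ\delta_r$ and $V=r^{-Q\kappa_2}\tilde V\circ\delta_r$.
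\end{proposition}

\begin{proof}
In this proof a tilde marks the quantities belonging to $(\tilde U,\tilde V)$. The statement is symmetric in the two solutions, so we may assume $\tilde M\geq M$.

\textbf{Step 1.} \textit{The system in logarithmic variables.} Define probability densities on $\R^2$ by $\nu_i=c_nM^{-1}\mu_ie^{\ell}$. By \eqref{decay}, for some $\epsilon\in(0,1)$,
\begin{equation}\label{expdecay}
 \nu_i(s)\leq\frac{Ce^{ns_1+s_2}}{(1+e^{s_1}+e^{s_2})^{(n+1)(1+\epsilon)}}\leq Ce^{-\epsilon|s_1|}e^{-\epsilon|s_2|},
\end{equation}
and the same holds for $\tilde\nu_i$. Put $\beta=1+\kappa_1+\kappa_2$ and
$$\Psi(s,s')=\log\bar K(s,s')-\kappa_1\ell(s)-\kappa_2\ell(s')-(\kappa_1+\kappa_2)\log c_n .$$
This function does not depend on the solution. It differs from $\log\bar K$ by an affine function, so it has bounded gradient and satisfies \eqref{logconvex}, with the same equality case.

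Averaging the first equation of \eqref{system} over $\Omega_s$ gives
\begin{equation}\label{averaged}
 U(s)=c_n\int_{\R^2}\bar K(s,s')V(s')^{-q_2}e^{\ell(s')}ds',
\end{equation}
or equivalently
\begin{equation}\label{logsystem}
 \nu_1(s)^{-\kappa_1}=M^\beta\int_{\R^2}e^{\Psi(s,s')}\nu_2(s')^{1+\kappa_2}ds' .
\end{equation}
The second equation is transformed in the same way. Hence
$$\Pi(s,s')=M^\beta\nu_1(s)^{1+\kappa_1}e^{\Psi(s,s')}\nu_2(s')^{1+\kappa_2}$$
is a probability density on $\R^4$ with marginals $\nu_1$ and $\nu_2$. From now on $\E$ denotes integration against $\Pi$. Since $\nabla\Psi$ is bounded, we may differentiate \eqref{logsystem} and its companion under the integral sign. We get
\begin{equation}\label{differentiated}
 \int\Pi\,\nabla_s\Psi\,ds'=-\kappa_1\nabla\nu_1(s),\qquad\int\Pi\,\nabla_{s'}\Psi\,ds=-\kappa_2\nabla\nu_2(s').
\end{equation}
In particular $|\nabla\nu_i|\leq C\nu_i$.

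\textbf{Step 2.} \textit{Comparison of the two solutions.} By \eqref{expdecay}, Lemma \ref{lem Knothe} provides a map $T^i=\mathrm{id}+X^i$ carrying $\nu_i$ to $\tilde\nu_i$, with Jacobian $J_i$. Both densities have finite first moments, so $X^i\in L^1(\nu_i\,ds)$. Thus Lemma \ref{lem parts} applies on almost every line parallel to a coordinate axis. As in Section \ref{sec sym}, we obtain $\dv X^i\in L^1(\nu_i\,ds)$ and $\int\nu_i\dv X^i=-\int X^i\cdot\nabla\nu_i$. By \eqref{differentiated}, the function
$$Z(s,s')=X^1(s)\cdot\nabla_s\Psi+X^2(s')\cdot\nabla_{s'}\Psi-\kappa_1\dv X^1(s)-\kappa_2\dv X^2(s')$$
is therefore integrable against $\Pi$, and $\E Z=0$.

The inequality $\log r\leq r-1$ gives $\log J_i\leq\dv X^i$. Combining this with Lemma \ref{lem logconvex}, we find
\begin{equation}\label{pointwise}
 \Xi(s,s'):=e^{\Psi(T^1s,T^2s')-\Psi(s,s')}J_1(s)^{-\kappa_1}J_2(s')^{-\kappa_2}\geq e^{Z(s,s')} .
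\end{equation}
Now change variables in the identity $\iint\tilde\Pi=1$, using $(\tilde\nu_i\circ T^i)J_i=\nu_i$. This gives
$$1=(\tilde M/M)^\beta\,\E\,\Xi\geq(\tilde M/M)^\beta\,\E e^Z\geq(\tilde M/M)^\beta\geq1 .$$

\textbf{Step 3.} \textit{The equality case.} It follows that $\tilde M=M$ and that \eqref{pointwise} is an equality a.e., hence everywhere by continuity. Lemma \ref{lem logconvex} then gives
$$X^1_1(s)=X^1_2(s)=X^2_1(s')=X^2_2(s')\qquad\text{for all }s,s' .$$
So all four components equal one constant, which we write as $2\log r$. Translation of both $s_1$ and $s_2$ by $2\log r$ corresponds to the dilation $\delta_r$, and it multiplies $e^{\ell}$ by $r^Q$. Therefore $\mu_i=r^Q\tilde\mu_i\circ\delta_r$ for $i=1,2$. Since $U=\mu_1^{-\kappa_1}$ and $V=\mu_2^{-\kappa_2}$, the proposition follows.
\end{proof}

\section{Sharp reversed HLS inequalities on $\Hn$ and $\Sn$}\label{sec sharp}

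\begin{proof}[Proof of Theorem \ref{thm main}]
(1) Condition \eqref{hyperbola} is necessary by Lemma \ref{lem basic}. If it holds, the exponents $p_i=1-1/q_i$ satisfy \eqref{admissible}, and Proposition \ref{prop exist} provides a positive solution.

(2) By Proposition \ref{prop cylindrical}, a left translate $(U_0,V_0)$ of this solution is cylindrical. It is $C^1$ by Lemma \ref{lem basic}. It is nondecreasing in $|z|$ and $|t|$ by \eqref{averaged} and Lemma \ref{lem logconvex}. Since $Q(\kappa_1+\kappa_2)=\lambda$, a change of variables shows that all the pairs \eqref{family} solve \eqref{system}. Conversely, every positive solution has the form \eqref{family} by Propositions \ref{prop cylindrical} and \ref{prop unique}.

(3) By Proposition \ref{prop exist} and part (2), every extremal pair has the stated form, and at least one extremal pair exists. The quotient $\mathcal J$ takes the same value on all pairs of the stated form, so all of them are extremal.
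\end{proof}

\begin{proof}[Proof of Corollary \ref{cor conformal}]
Let $W(z,t)=((1+|z|^2)^2+t^2)^{1/2}$, so that $H=W^{-Q-m}$. We use the Cayley transformation
$$\mathcal C(z,t)=\Bigl(\frac{2z}{1+|z|^2-it},\ \frac{1-|z|^2+it}{1+|z|^2-it}\Bigr),$$
which maps $\Hn$ onto $\Sn$ minus a point. Its Jacobian is $2^{2n+1}W^{-Q}$ (see \cite{FL}, where the sign of $t$ is reversed), and \eqref{A} gives
\begin{equation}\label{Cayley}
 \bigl|1-\mathcal C(u)\cdot\overline{\mathcal C(v)}\bigr|=\frac{2|A(u,v)|}{W(u)W(v)} .
\end{equation}
The mean value $d_\alpha$ of $|1-\xi\cdot\bar\eta|^m$ over $\eta\in\Sn$ does not depend on $\xi$. To compute it, expand $(1-\eta_1)^{m/2}$ in a power series and use that the mean of $|\eta_1|^{2k}$ is $k!/(N)_k$. Gauss's summation formula gives
$$d_\alpha=\sum_{k\geq0}\frac{\bigl((-m/2)_k\bigr)^2}{k!\,(N)_k}=\frac{\Gamma(N)\Gamma(N+m)}{\Gamma^2(N+m/2)}=\frac{n!\,\Gamma(\alpha/2)}{\Gamma^2((Q+\alpha)/4)} .$$
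Put $\omega_n=\int W^{-Q}du=2^{-2n-1}|\Sn|=\pi^{n+1}/(2^{2n}n!)$. By \eqref{Cayley},
\begin{equation}\label{IH}
 IH=2^{-m}\omega_nd_\alpha W^m .
\end{equation}

(1) If $U$ solves the equation, then $(U,U)$ solves \eqref{system} with $q_1=q_2=q$. So \eqref{hyperbola} forces $q=1+2Q/\lambda=\frac{\alpha+Q}{\alpha-Q}$. For this $q$ we have $mq=Q+m$, and \eqref{IH} shows that $bW^m$ is a solution when $b^{q+1}=2^{-m}\omega_nd_\alpha$. Theorem \ref{thm main}(2) gives all the others.

(2) By part (1) and Theorem \ref{thm main}(3), $(H,H)$ is the only extremal pair up to the symmetries. Since $H^{p_\alpha}=W^{-Q}$, identity \eqref{IH} yields
$$\Lambda=\mathcal J(H,H)=2^{-m}d_\alpha\omega_n^{2-2/p_\alpha}=d_\alpha\bigl(2^{n+1}\omega_n\bigr)^{-\lambda/Q}=D_{n,\alpha}.$$

(3) Let first $p=p_\alpha$, and put $F=H\cdot(f\circ\mathcal C)$ and $G=H\cdot(g\circ\mathcal C)$. By \eqref{Cayley}, the left side of \eqref{sphere} divided by $\|f\|_{p_\alpha}\|g\|_{p_\alpha}$ is a fixed multiple of $\mathcal J(F,G)$. By part (2) it is minimized by $f=g=1$, which is \eqref{sphere}.

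Now let $p<p_\alpha$. We may assume that the left side of \eqref{sphere} is finite. The argument of Lemma \ref{lem potential}(1) then shows that $f,g\in L^1(\Sn)\subset L^{p_\alpha}(\Sn)$. By H\"older's inequality, $\|f\|_{p_\alpha}\geq|\Sn|^{1/p_\alpha-1/p}\|f\|_p$, with equality only for constant $f$, and likewise for $g$. Combining this with the case $p=p_\alpha$ completes the proof.
\end{proof}

\end{document}
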